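# The value of Goldberg's constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be holomorphic in the unit disk, with finite, positive and different numbers of zeros and 1‑points. In 1973 Goldberg posed the problem of finding the smallest radius $A_2$ of a disk about the origin that can contain all these points. We prove the conjecture of Bergweiler and Eremenko that $A_2=\mu\approx0.0252896$, and we determine all extremal functions. The proof adapts Fortier Bourque's analysis of local maxima of the modulus of extension from conformal embeddings to maps with branch points.

## 1. Introduction

Let $\mathcal F$ be the class of holomorphic functions in the unit disk $\mathbb D$ whose numbers of zeros and of 1‑points, counted with multiplicity, are finite, positive and different. Put
$$Z(f)=f^{-1}(\{0,1\}),\qquad \rho(f)=\max_{z\in Z(f)}|z|,\qquad A_2=\inf_{f\in\mathcal F}\rho(f).$$

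**Previous results.** Goldberg [G] proved $0.0000038<A_2<0.0319$. The lower bound was raised to $10^{-5}$ by Blondel, Rupp and Shapiro [BRS], and to $0.0012$ by Batra [Ba]. The best bounds known to me are those of Bergweiler and Eremenko [BE], who built on work of Jenkins and Dubinin:
$$0.00587<A_2\le\mu\approx0.0252896 .$$

The number $\mu$ is defined as follows. Take the subgroup of $\pi_1(\mathbb C\setminus\{0,1\})$ generated by the square of the standard loop about $0$ and the standard loop about $1$. The corresponding covering can be written as
$$h:\mathbb D\setminus\{-\mu,\mu\}\to\mathbb C\setminus\{0,1\}.$$
It extends to a function $h\in\mathcal F$ with a double zero at $-\mu$ and a simple 1‑point at $\mu$.

Bergweiler and Eremenko proved that $h$ is extremal among functions for which $Z(f)$ has only two points, and conjectured that $A_2=\mu$. The inequality $\rho(f)\ge\mu$ remained open even for one simple zero and two simple 1‑points [BE, E1, E2].

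The related Belgian chocolate problem was recently solved by Liu and by Ji, Wang and Yu; see [JWY]. It concerns only real functions with a zero at $0$ and 1‑points at $\pm it$, so it gives no lower bound for $A_2$.

**The new result.**

> **Theorem 1.** Every $f\in\mathcal F$ satisfies $\rho(f)\ge\mu$. Equality holds if and only if $f(z)=h(e^{i\theta}z)$ or $f(z)=1-h(e^{i\theta}z)$ for some real $\theta$. In particular, $A_2=\mu$.

Goldberg showed that the infimum $A_4$ of $\rho$ over polynomials in $\mathcal F$ equals $A_2$, so $A_4=\mu$ too. His other three constants $A_0=A_1=A_3$ were found in [BE]. Thus all five are now known.

**Method.** Fortier Bourque [FB] studies a conformal embedding through its *modulus of extension*, the size of the largest collar across which it extends as an embedding. At a local maximum, quasiconformal deformation produces a quadratic differential that is positive along the boundary. This forces the map to be essentially rigid, so local maxima are global.

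Goldberg's problem has the same form. The number $\frac1{2\pi}\log\frac1{\rho(f)}$ is the modulus of the collar $\rho(f)<|z|<1$, across which $f$ extends without acquiring zeros or 1‑points. Our maps are not injective, so Ioffe's theorem, the main tool of [FB], does not apply. We obtain the quadratic differential by moving a branch point instead, and then prove the following rigidity statement. Give $\mathcal F$ the topology of locally uniform convergence.

> **Theorem 2.** Let $f$ be a local minimum of $\rho$ on $\mathcal F$ with $\rho(f)\le0.0256$. Then $Z(f)$ consists of two points, one simple and one double.

Section 3 constructs the differential and uses it to confine all critical points to the disk $|z|\le\rho(f)$. Sections 4–6 show that, up to replacing $f$ by $1-f$, there are exactly one zero, two 1‑points and one critical point. If the 1‑points were distinct, the differential would place the critical point almost exactly at the orthocenter of the triangle $Z(f)$. Section 7 rules this out.

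Apart from the quoted constants $\mu$ and $K$ below, every numerical step is an evaluation of elementary functions.

## 2. Quoted results, and reduction to Theorem 2

**(BE)** [BE, Theorems 1.4 and 1.5.] We have $\mu\approx0.0252896$; only $\mu\le0.0256$ is used. If $f\in\mathcal F$ has a single zero, which is double, and a single 1‑point, which is simple, then $\rho(f)\ge\mu$. Equality holds only for $f(z)=h(e^{i\theta}z)$.

**(HJ)** [H, J.] The hyperbolic metric of curvature $-1$ on $\mathbb C\setminus\{0,1\}$ has density at least
$$\frac1{|w|\,\bigl(\bigl|\log|w|\bigr|+K\bigr)},\qquad K=\frac{\Gamma(1/4)^4}{4\pi^2}<4.38 .$$

We also use the Ahlfors–Bers theorem on differentiable dependence of solutions of the Beltrami equation [AB], and classical properties of the modular function. We shall repeatedly use
$$\operatorname{Re}\frac z{z-w}\ge\frac12\quad(|w|\le|z|,\ w\ne z),\qquad \operatorname{Re}\frac w{1-w}\ge-\frac{|w|}{1+|w|}\quad(|w|<1),\tag{1}$$
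and Harnack's inequalities for a harmonic function $\psi\ge0$ in $|z|<t$:
$$\frac{t-|z|}{t+|z|}\,\psi(0)\le\psi(z)\le\frac{t+|z|}{t-|z|}\,\psi(0),\qquad|\nabla\psi(z)|\le\frac{2t}{t^2-|z|^2}\,\psi(z).\tag{2}$$

**Theorem 2 implies Theorem 1.** We first recall Goldberg's observation that the infimum is attained. Let $\rho(f_j)\to A_2$. By Montel's theorem, a subsequence converges locally uniformly in the spherical metric on $A_2<|z|<1$.

For large $j$, the image of $|z|=\frac12$ under $f_j$ has non-zero and different winding numbers about $0$ and $1$. It therefore meets each of $(-\infty,0)$, $(0,1)$ and $(1,\infty)$. The closures of these intervals in the sphere have no common point, so the limit is non-constant. By Hurwitz's theorem it omits $0,1,\infty$ in the annulus. By the maximum principle the subsequence converges in $\mathbb D$. By the argument principle its limit lies in $\mathcal F$, and so it attains $A_2$.

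Now let $f$ be any function with $\rho(f)=A_2$. Since $A_2\le\mu\le0.0256$, Theorem 2 shows that (BE) applies to $f$ or to $1-f$. This gives both $A_2=\mu$ and the equality statement. ∎

## 3. The quadratic differential at a local minimum

**Proposition 3.** Let $f$ be a local minimum of $\rho$, and put $r=\rho(f)$. Let $z_1,\dots,z_m$ be the distinct points of $Z(f)$ on $|z|=r$. Suppose that $f'(p)=0$ and $p\notin Z(f)$. Then there are $t_j\ge0$ with
$$\sum t_j=1,\qquad\sum t_jz_j=0,\qquad q(p)=0,$$
where
$$q(z)=\sum_j t_j\left(\frac1{z_j(z-z_j)}+\frac{\bar z_j^{\,2}}{1-\bar z_jz}\right).$$
Moreover, $|p|<r$.

*Proof.* We use a form of Schiffer's interior variation. Choose a closed disk about $p$ in $\mathbb D\setminus Z(f)$ that contains no other critical point. Let $\chi$ be a smooth function supported in this disk and equal to $1$ near $p$. For $\alpha\in\mathbb C$ and small real $s$, put
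$$f_s(z)=f(z)+s\alpha\,\chi(z)\frac{f'(z)}{z-p}.$$
Then $f_s$ has the same zeros and 1‑points as $f$, and equals $f$ near them. It is holomorphic off the support of $\bar\partial\chi$, and $f'\neq0$ on that support. Hence $\bar\partial f_s=\nu_s\,\partial f_s$, where $\nu_s$ vanishes off that support and
$$\nu_s=s\alpha\,\frac{\bar\partial\chi}{z-p}+O(s^2)$$
uniformly.

Let $w_s$ be the quasiconformal self-map of $\mathbb D$ with coefficient $\nu_s$ that fixes $0$ and $1$. By [AB], $w_s(z)=z+sW(z)+o(s)$. Here $W$ is continuous on $\overline{\mathbb D}$, tangent to the unit circle, and satisfies $\bar\partial W=\alpha\,\bar\partial\chi/(z-p)$. The vector field
$$W_0(z)=\alpha\,\frac{\chi(z)-1}{z-p}+\frac{\bar\alpha z^3}{1-\bar pz}$$
has the same three properties. So $W-W_0$ is an infinitesimal automorphism of $\mathbb D$. After composing $w_s$ with automorphisms tending to the identity, we may therefore arrange that
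$$W=W_0+\eta-\bar\eta z^2$$
for any prescribed $\eta\in\mathbb C$.

The functions $f_s\circ w_s^{-1}$ are holomorphic, belong to $\mathcal F$, and tend to $f$ as $s\to0$. Their zeros and 1‑points form the set $w_s(Z(f))$, and
$$\frac d{ds}\Big|_{s=0}\log|w_s(z_j)|=\operatorname{Re}\left[\eta\Big(\frac1{z_j}-\bar z_j\Big)+\alpha\Big(\frac1{z_j(p-z_j)}+\frac{\bar z_j^{\,2}}{1-\bar z_jp}\Big)\right].$$
As $\alpha$ and $\eta$ vary, these vectors of derivatives form a linear subspace of $\mathbb R^m$. By local minimality, it contains no vector whose entries are all negative. By separation, it is orthogonal to some vector $(t_j)$ with $t_j\ge0$ and $\sum t_j=1$. Since $1/z_j-\bar z_j=(r^{-2}-1)\bar z_j$, varying $\eta$ gives $\sum t_jz_j=0$. Varying $\alpha$ gives $q(p)=0$.

Finally, $\sum t_jz_j=0$ implies
$$z^2q(z)=\sum_jt_j\left(\frac z{z-z_j}+\frac{\bar z_jz}{1-\bar z_jz}\right).$$
By (1), this has positive real part for $r\le|z|<1$, $z\ne z_j$. Hence $|p|<r$. ∎

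The last formula also shows that the differential $-q\,dz^2$ is positive along the unit circle. It has at most simple poles, all in $Z(f)$. So it lies in the cone $\mathcal Q^+(\mathbb D\setminus Z(f))$ of [FB].

## 4. A Schottky-type estimate on the collar

Fix the constants
$$\varepsilon=0.16,\qquad L=2\log\frac1\varepsilon=3.66516\ldots,\qquad c=\frac\pi L=0.85714\ldots,$$
$$\ell=\pi c=2.69281\ldots,\qquad R=\tfrac12\cosh\ell=3.71022\ldots,\qquad T=11.5 .$$
Note that $e^{-L}=0.0256$ and $L/2<\log T<2L/3$.

Let $\lambda:\mathbb H\to\mathbb C\setminus\{0,1\}$ be the modular covering,
$$\lambda(\tau)=16x\prod_{k\ge1}\left(\frac{1+x^{2k}}{1+x^{2k-1}}\right)^8,\qquad x=e^{i\pi\tau}.$$
We use two facts that can be read off from its standard fundamental domain.

* If $\lambda(\tau)\in(1,\infty)$, then $\operatorname{Im}\tau\le\frac12$.
* $\lambda$ maps $\{\tau\in\mathbb H:0<\operatorname{Re}\tau<1,\ |\tau-1|>1\}$ conformally onto the upper half of $\mathbb D$. The vertical sides go to the real diameter, with $\lambda(iy)$ decreasing from $1$ to $0$. The quarter circle from $0$ to $1+i$ goes to the semicircle from $1$ to $-1$.

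**Lemma 4.** Let $w\in\mathbb C\setminus\{0,1\}$. If every solution of $\lambda(\tau)=1/w$ has $\operatorname{Im}\tau\le y$, then
$$\log|w|\le\Phi(y):=\pi y-\log16+8\log(1+e^{-\pi y}).$$

*Proof.* The product formula gives
$$-\log\lambda(iy)=\pi y-\log16+8\sum_{k\ge1}(-1)^{k-1}\log(1+e^{-k\pi y})\le\Phi(y).$$
So it suffices to show that $u=1/w$ satisfies $|u|\ge\lambda(iy)$. We may assume $|u|<1$.

Let $Y$ be the imaginary part of the inverse of the conformal map above, extended by $Y(\bar u)=Y(u)$. Then $\pi Y(u)+\log|u|$ is harmonic in $\mathbb D$ and continuous on $\overline{\mathbb D}$. Its boundary values are even in $\arg u$ and increasing on $[0,\pi]$. Its angular derivative is thus the Poisson integral of an odd measure that is positive on the upper semicircle, so it is non-negative in the upper half-disk. Therefore $Y(|u|)\le Y(u)\le y$, and $|u|=\lambda(iY(|u|))\ge\lambda(iy)$. ∎

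**Lemma 5.** Let $\psi$ be positive and harmonic in $\mathbb H$, with $\psi(ie^{\ell})\le\frac12$ and $\psi(ie^{-\ell})\le\frac12$. Then $\psi(ie^s)\le R\operatorname{sech}s$ for $|s|\le\ell$.

*Proof.* By the Herglotz representation, $\psi(ie^s)$ is a positive superposition of the functions $k(s)=e^s$ and $k(s)=(e^s+t^2e^{-s})^{-1}$, $t\in\mathbb R$. Each $1/k$ is a linear combination of $e^{s}$ and $e^{-s}$, so
$$\frac1{k(s)}=\frac{\alpha_+}{k(\ell)}+\frac{\alpha_-}{k(-\ell)},\qquad\alpha_\pm=\frac{\sinh(\ell\pm s)}{\sinh2\ell}\ge0 .$$
The Cauchy–Schwarz inequality gives
$$(\alpha_++\alpha_-)^2\,k(s)\le\alpha_+k(\ell)+\alpha_-k(-\ell).$$
This inequality is linear in $k$, so it also holds for $\psi(ie^s)$. Since $\alpha_++\alpha_-=\cosh s/\cosh\ell$, the lemma follows. ∎

Define the $2\pi$-periodic function
$$U(\theta)=\pi R\sum_{j\in\mathbb Z}\operatorname{sech}\bigl(c(\theta+2\pi j)\bigr)-\log16 .$$

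**Lemma 6.** Let $G$ be holomorphic and omit $0,1$ in $1<|z|<e^L$. Suppose that $G(-1/\varepsilon)\in(0,1)$. Then:

(i) $\log|G(e^{i\theta}/\varepsilon)|\le U(\theta)$ for all $\theta$;

(ii) $\log|G|\le17.42$ on $|z|=T$.

*Proof.* The map $z\mapsto\exp(ic\log z)$ identifies the universal cover of the annulus with $\mathbb H$. It sends $e^{i\theta}/\varepsilon$ to $ie^{-c\theta}$. Every lift $\tau:\mathbb H\to\mathbb H$ of $1/G$ through $\lambda$ satisfies $\operatorname{Im}\tau(ie^{\pm\ell})\le\frac12$. Lemma 5 gives
$$\operatorname{Im}\tau(ie^{-c\theta})\le R\operatorname{sech}c\theta\qquad(|\theta|\le\pi).\tag{3}$$
The values of all lifts at a point exhaust a fiber of $\lambda$. So Lemma 4 gives
$$\log|G(e^{i\theta}/\varepsilon)|\le\Phi(R\operatorname{sech}c\theta)\qquad(|\theta|\le\pi).$$

(i) Put $u=\ell-c|\theta|\in[0,\ell]$ and
$$y=R\operatorname{sech}(\ell-u)\ge\tfrac12,\qquad\tilde y=R\operatorname{sech}(\ell+u).$$
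Keeping two terms of the series gives $U(\theta)\ge\pi y+\pi\tilde y-\log16$. It therefore suffices to prove
$$8y\log(1+e^{-\pi y})\le\pi y\tilde y=\frac{\pi}{4\,(1+\sinh^2u/\cosh^2\ell)} .$$
The left side decreases in $y$ for $y\ge\frac12$. If $u\le1$, it is at most $4\log(1+e^{-\pi/2})<0.756$, while the right side exceeds $0.766$. If $u\ge1$, then $y>1$, so the left side is at most $8e^{-\pi}<0.35$, while the right side is at least $\pi/8>0.39$.

(ii) By (3), $\operatorname{Im}\tau\le R$ above the circle $|z|=1/\varepsilon$, for every lift. Points above $|z|=T$ have argument $c\log T\in(\pi/2,2\pi/3)$ in $\mathbb H$. They are thus within hyperbolic distance $\log\sqrt3$ of the imaginary axis. Harnack's inequality gives $\operatorname{Im}\tau\le\sqrt3R$ at these points. Now apply Lemma 4, noting that $\Phi(\sqrt3R)<17.42$. ∎

**Set-up for the proof of Theorem 2.** From now on, $f$ is as in Theorem 2, $r=\rho(f)$, and
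$$F(z)=f(rz).$$
This function is holomorphic in $|z|<e^L$. Its zeros and 1‑points lie in $\overline{\mathbb D}$, and by Proposition 3 so do all its critical points. Replacing $f$ by $1-f$ if necessary, assume that $F$ has $n$ zeros and $n'$ 1‑points, with $1\le n<n'$.

The image of $|z|=1/\varepsilon$ meets both $(0,1)$ and $(1,\infty)$. Rotate so that $F(-1/\varepsilon)\in(0,1)$. Lemma 6(i), applied to $F$ and $1-F$, gives
$$\log|F(e^{i\theta}/\varepsilon)|\le U(\theta),\qquad\log|1-F(e^{i\theta}/\varepsilon)|\le U(\theta).\tag{4}$$

Lemma 6(ii), applied to $F$ and to a rotation of $1/F$, gives $\bigl|\log|F|\bigr|\le17.42$ on $|z|=T$. The hyperbolic density of the annulus is $c/\bigl(|z|\sin(c\log|z|)\bigr)$. So the Schwarz–Pick lemma and (HJ) give
$$\left|\frac{zF'(z)}{F(z)}\right|\le\frac{2c}{\sqrt3}\,(17.42+4.38)<21.6\qquad(|z|=T).\tag{5}$$

**Lemma 7.** There is no positively oriented circle in $|z|<e^L$ that surrounds $\overline{\mathbb D}$ and along which $\arg F$ is strictly increasing.

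*Proof.* The image of such a circle would meet the positive real axis exactly $n$ times. It would then wind at most $n$ times about $1$, contradicting $n'>n$. ∎

## 5. There is only one zero

**Proposition 8.** $n=1$.

*Proof.* Suppose that $n\ge2$, so $n'\ge3$. We show that $\log|F|$ must be close to its majorant $U$, and that this contradicts Lemma 7.

Since $\int_{\mathbb R}\operatorname{sech}(c\theta)e^{-ik\theta}\,d\theta=L\operatorname{sech}(kL/2)$, the Fourier series of $U$ is
$$U(\theta)=U_0+4B\sum_{k\ge1}\frac{\varepsilon^k}{1+\varepsilon^{2k}}\cos k\theta,\qquad B=\frac{RL}2<6.8,\qquad U_0=B-\log16 .$$
In particular, $e^{U_0}<56.12$.

Let $m_0$ be the mean of $\log|F|$ on $|z|=1/\varepsilon$. By Jensen's formula and (4),
$$1\le|F(0)|+|1-F(0)|\le\varepsilon^2e^{m_0}+\varepsilon^3e^{U_0}<\varepsilon^2e^{m_0}+0.23 .$$
Hence
$$U_0-m_0<\log\frac{56.12\cdot0.0256}{0.77}<0.624.\tag{6}$$

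Let $b_1,\dots,b_n$ be the zeros of $F$, and write
$$F=Pe^V,\qquad P(z)=\prod_{j=1}^n\frac{\varepsilon(z-b_j)}{1-\varepsilon^2\bar b_jz}.$$
Then $|P|=1$ on $|z|=1/\varepsilon$. Let $\widehat U$ be the harmonic function in $|z|<1/\varepsilon$ with boundary values $U$. By (4), $\psi=\widehat U-\operatorname{Re}V$ is non-negative, and $\psi(0)=U_0-m_0$. By (2) and (6),
$$|\nabla\psi|\le\frac{2\varepsilon}{(1-\varepsilon)^2}\,\psi(0)<0.283\qquad(|z|=1).$$

The radial derivative of $\widehat U$ at $e^{i\theta}$ is $4B\sum_{k\ge1} d_k\cos k\theta$, where $d_k=k\varepsilon^{2k}/(1+\varepsilon^{2k})$. We have
$$4d_2<d_1<0.02497,\qquad d_2>0.00130,\qquad\sum_{k\ge3}d_k<0.00006 .$$
Because $d_1>4d_2$, the minimum of $d_1\cos\theta+d_2\cos2\theta$ is $-d_1+d_2$. So the radial derivative is greater than $-27.2\cdot0.02373>-0.646$. It follows that
$$\operatorname{Re}\,zV'(z)>-0.646-0.283=-0.929\qquad(|z|=1).$$

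On the other hand, (1) gives
$$\operatorname{Re}\frac{zP'(z)}{P(z)}\ge n\left(\frac12-\frac{\varepsilon^2t}{1+\varepsilon^2t}\right)\qquad(|z|=t,\ 1<t<1/\varepsilon).$$
Since $n\ge2$, this exceeds $0.95$ when $t$ is close to $1$. Thus $\operatorname{Re}(zF'/F)>0$ on $|z|=t$ for $t$ slightly greater than $1$, contradicting Lemma 7. ∎

## 6. One critical point and two 1‑points

Let $b$ be the zero of $F$, and write
$$F(z)=(z-b)e^{v(z)},\qquad g(z)=(z-b)\frac{F'(z)}{F(z)}=1+(z-b)v'(z).$$
The zeros of $g$ are the critical points of $F$, so they all lie in $\overline{\mathbb D}$. Also $g(b)=1$. By (5) and the maximum principle,
$$|g|\le21.6\cdot\frac{12.5}{11.5}<23.5\qquad(|z|\le T).\tag{7}$$

**Lemma 9.** The function $g$ has exactly one zero, counted with multiplicity.

*Proof.* Suppose that $g$ has two zeros $p_1,p_2$, possibly equal. The maximum principle for $g/((z-p_1)(z-p_2))$ gives
$$1=|g(b)|\le\frac{4\cdot23.5}{10.5^2}<1,$$
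which is absurd.

Suppose that $g$ has no zero, and choose $\log g$ with $\log g(b)=0$. By (7), $\log23.5-\log g$ has positive real part in $|z-b|<10.5$. The Herglotz formula then gives, on $|z-b|=2.1$,
$$|\arg g|\le\frac{2\cdot0.2}{1-0.2^2}\,\log23.5<1.32<\frac\pi2 .$$
The derivative of $\arg F$ with respect to the angle on this circle is $\operatorname{Re}g>0$. This contradicts Lemma 7. ∎

Let $p\in\overline{\mathbb D}$ be the zero of $g$, and write $g(z)=(z-p)e^{\beta(z)}$.

**Lemma 10.** We have $|p-b|>0.44$. On $\overline{\mathbb D}$ we have $|\beta'|\le0.38$ and $|v'|\le2.24$.

*Proof.* By (7) and the maximum principle, $|e^\beta|\le23.5/10.5<2.24$ in $|z|\le T$. So $\psi=\log2.24-\operatorname{Re}\beta$ is positive and harmonic there. From $|b-p|\,|e^{\beta(b)}|=1$ we get
$$|b-p|>\frac1{2.24}>0.44,\qquad\psi(b)\le\log4.48<1.5 .$$
By (2), on $\overline{\mathbb D}$,
$$\psi\le1.5\left(\frac{12.5}{10.5}\right)^2<2.13,\qquad|\beta'|=|\nabla\psi|\le0.176\,\psi<0.38 .$$
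Consequently, on $\overline{\mathbb D}$,
$$|g'|\le|e^\beta|\,(1+2|\beta'|)\le2.24\,e^{-\psi}(1+\psi)\le2.24 .$$
Since $v'(z)=(g(z)-g(b))/(z-b)$, the bound on $v'$ follows. ∎

**Proposition 11.** $n'=2$.

*Proof.* We use the classical bound for a winding number in terms of total curvature. We have $F'=(z-p)e^{v+\beta}$. Put $k(z)=z\,(v'(z)+\beta'(z))$. By Lemma 10, we can choose $t>1$ so that $|k|\le2.7$ on $|z|=t$. The closed curve $\gamma(\theta)=F(te^{i\theta})$ is regular, and
$$\frac d{d\theta}\arg\gamma'=\left(\operatorname{Re}\frac z{z-p}-\frac12\right)+\left(\frac32+\operatorname{Re}k(z)\right),\qquad z=te^{i\theta}.$$
The first bracket is non-negative and has mean $\frac12$. Since $k(0)=0$, the function $\operatorname{Re}k$ has mean zero, and its mean square is half that of $|k|$. By Cauchy–Schwarz,
$$\frac1{2\pi}\int|d\arg\gamma'|\le\frac12+\sqrt{\frac94+\frac{2.7^2}2}<3 .$$

The curve winds $n'$ times about $1$, so it meets every line through $1$ at least $2n'$ times. By Rolle's theorem, its tangent is parallel to that line at least $2n'$ times. Integrating over directions in $[0,\pi)$ gives $\int|d\arg\gamma'|\ge2\pi n'$. Hence $n'<3$, and so $n'=2$. ∎

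## 7. The two 1‑points coincide

Suppose that the 1‑points $a_1,a_2$ of $F$ are distinct. We derive a contradiction, which completes the proof of Theorem 2.

**Step 1: the critical point is almost the orthocenter.** The points $(\zeta_1,\zeta_2,\zeta_3)=(a_1,a_2,b)$ are all simple, so none of them is $p$. Apply Proposition 3 to the critical point $rp$ of $f$, giving weight $t_j=0$ to any $\zeta_j$ that is not on the unit circle. Put
$$S(z)=\sum_{t_j>0}\frac{t_j\bar\zeta_j}{z-\zeta_j}.$$
The equation $q(rp)=0$ reads $S(p)=r^4S(r^2p)$. Hence
$$|S(p)|\le\frac{r^4}{1-r^2}<10^{-6}.\tag{8}$$

If some weight vanishes, then $\sum t_j\zeta_j=0$ forces the other two points to be antipodal, say $\pm\zeta$, with weights $\frac12$. Then $S(z)=1/(z^2-\zeta^2)$ and $|S(p)|\ge\frac12$, contradicting (8).

So all three weights are positive. The three points lie on the unit circle, and $0$ is interior to their triangle. The estimates of Lemma 10 are invariant under rotation, so after rotating and relabeling we may assume
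$$a_1=e^{-i\phi},\qquad a_2=e^{i\phi},\qquad b=-e^{i\kappa},\qquad|\kappa|<\phi<\frac\pi2 .$$

The relations $\sum t_j=1$ and $\sum t_j\zeta_j=0$ give $S(z)=z^{-2}+O(z^{-4})$ at infinity. Therefore
$$S(z)=\frac{z-p_0}{(z-a_1)(z-a_2)(z-b)},\qquad p_0=a_1+a_2+b=b+2\cos\phi .$$
The point $p_0$ is the orthocenter of the triangle.

Put $\sigma=\sin\phi$ and $\Delta=|p-p_0|$. By (8),
$$\Delta\le10^{-6}\,|p-a_1|\,|p-a_2|\,|p-b| .$$
Each of the three distances is at most $2$. Since $-b$ lies on the shorter arc between $a_1$ and $a_2$, we also have $|p_0-a_j|\le2\sigma$ for $j=1,2$. Thus $\Delta\le4\cdot10^{-6}(2\sigma+\Delta)$, which gives $\Delta\le\sigma$. Substituting this back,
$$\Delta\le2\cdot10^{-6}(3\sigma)^2<10^{-4}\sigma^2.\tag{9}$$
By Lemma 10, $2\cos\phi=|p_0-b|>0.44-\Delta>0.4$.

**Step 2: an integral that vanishes.** Let $\Gamma$ be the segment $z=\cos\phi+iy$, $-\sigma\le y\le\sigma$, from $a_1$ to $a_2$. On $\Gamma$,
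$$|z-b|\ge\cos\phi+\cos\kappa>0.4 .\tag{10}$$
By the inscribed angle theorem,
$$\operatorname{Im}\int_\Gamma\frac{dz}{z-b}=\phi.\tag{11}$$

Since $F(a_1)=F(a_2)$, the integral $I=\int_\Gamma F'/F\,dz$ lies in $2\pi i\mathbb Z$. By (11) and Lemma 10,
$$|\operatorname{Im}I|\le\phi+2\cdot2.24<2\pi .$$
So $I=0$.

Put $E(z)=e^{\beta(z)-\beta(\cos\phi)}$. Since $F'/F=(z-p)e^\beta/(z-b)$, the equation $I=0$ becomes $J_1+J_2+J_3=0$, where
$$J_1=\int_\Gamma\frac{z-p_0}{z-b}\,dz,\qquad J_2=\int_\Gamma\frac{z-p_0}{z-b}\,(E-1)\,dz,\qquad J_3=(p_0-p)\int_\Gamma\frac{E}{z-b}\,dz .$$

**Step 3: the first term dominates.** By (11) and $p_0-b=2\cos\phi$,
$$\operatorname{Im}J_1=2(\sin\phi-\phi\cos\phi)=2\int_0^\phi u\sin u\,du\ge2\int_0^\phi\sin^2u\,\cos u\,du=\frac23\sigma^3 .$$

On $\Gamma$ we have
$$\left|\frac{z-p_0}{z-b}\right|^2=\frac{(\cos\kappa-\cos\phi)^2+(y+\sin\kappa)^2}{(\cos\kappa+\cos\phi)^2+(y+\sin\kappa)^2}.$$
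This increases with $|y+\sin\kappa|$, so it is largest at an endpoint of $\Gamma$. Evaluating there, with $u=(\phi-|\kappa|)/2$, gives
$$\left|\frac{z-p_0}{z-b}\right|\le\frac{\sin(\phi-u)}{\cos u}\le\sigma .$$
By Lemma 10, $|E-1|\le e^{0.38|y|}-1\le|y|/2$ on $\Gamma$. Hence
$$|J_2|\le\sigma\int_{-\sigma}^{\sigma}\frac{|y|}2\,dy=\frac12\sigma^3 .$$
By (9) and (10),
$$|J_3|\le10^{-4}\sigma^2\cdot2\sigma\cdot\frac{1.5}{0.4}<0.001\,\sigma^3 .$$

Since $\frac23>\frac12+0.001$ and $\sigma>0$, the sum $J_1+J_2+J_3$ cannot vanish. This contradiction shows that $a_1=a_2$. Theorem 2 follows, and with it Theorem 1. ∎
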